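\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbI}{\mathbb{I}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\title[Sharp noise sensitivity of minimum spanning trees]{Sharp Noise Sensitivity of Minimum Spanning Trees\\ beyond the Complete Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the noise threshold of the minimum spanning tree of $\bbZ^2$ with independent random weights. Let $r(n)$ be the width of the critical window of percolation at scale $n$. If a fraction $\eps\gg r(n)$ of the weights is resampled, then the tree at scale $n$ becomes asymptotically independent of the original one, and if $\eps\ll r(n)$ then its paths move by $o(n)$. For Gaussian noise the threshold is $r(n)^2$. Sensitivity holds uniformly over all events of the subtree spanned by random vertices, and over all events of the large near-critical clusters. We also prove that the large critical clusters of the hypercube and of tori of dimension $d\ge 11$, together with their minimum spanning forests, have noise threshold $V^{-1/3}$, where $V$ is the number of vertices. The sensitivity results all come from one inequality, a version of the revealment method that reaches the sharp threshold. It also gives a short proof of the Garban--Pete--Schramm threshold for planar crossing events.
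\end{abstract}
\maketitle

\section{Introduction}
Assign independent $\mathrm U[0,1]$ weights $W=(w_e)$ to the edges of a connected graph, and let $\bbM$ be its minimum spanning tree (MST). The tree records how the clusters of the percolation $\{e:w_e\le p\}$ merge as $p$ grows, and its long paths are formed while $p$ passes through the critical window. How much must the weights be perturbed before these paths are forgotten? This is a question of noise sensitivity in the sense of Benjamini, Kalai and Schramm~\cite{BKS}.

Israeli and Peled~\cite{IP} answered it for the complete graph. There the scaling limit of the MST~\cite{ABGM} decorrelates once a fraction $\eps\gg n^{-1/3}$ of the weights is resampled, and it is unaffected if $\eps\ll n^{-1/3}$. Thus the noise threshold is the width of the Erd\H{o}s--R\'enyi critical window. Their proof relies on the scaling limit and covers its continuity sets. They asked which functions of the tree are sensitive, and whether the threshold still follows the critical window under Gaussian noise. We take up these questions on graphs with a nontrivial geometry, by a method that needs neither a scaling limit nor continuity of the function.

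We consider two stationary processes $(W^t)_{t\ge0}$ with $W^0=W$, in which the edges evolve independently.
\begin{itemize}
\item \emph{Resampling noise.} Each weight is replaced by a fresh one at rate $1$. We put $\sigma(t)=t$.
\item \emph{Gaussian noise.} Here $w_e^t=\Phi(g_e^t)$, where $\Phi$ is the normal distribution function and $g_e$ is a stationary Ornstein--Uhlenbeck process with covariance $e^{-|t-s|}$. We put $\sigma(t)=\sqrt t$.
\end{itemize}
In both cases $\sigma(t)$ is the order of the probability that $w_e$ and $w^t_e$ lie on opposite sides of $1/2$. Throughout, $0<\eps\le1$, and a superscript $\eps$ marks an object built from $W^\eps$.

\subsection{The geometry of the planar MST}
On $\bbZ^2$, the graph $\bbM$ consists of the edges that are not the heaviest edge of any cycle, and it is almost surely a spanning tree~\cite{AM}. Fix distinct points $x_1,\dots,x_k\in\mathbb R^2$. Let $M_n$ be the family of paths of $\bbM$ between the vertices nearest to $nx_1,\dots,nx_k$, scaled by $1/n$. We compare curves in the uniform distance modulo reparametrization, denoted by $d$.

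Aizenman, Burchard, Newman and Wilson~\cite{ABNW} proved that the laws of $M_n$ are tight. Garban, Pete and Schramm~\cite{GPSmst} proved convergence for a version of the model on the triangular lattice. The critical window at scale $n$ has width
\[
r(n)=\frac1{n^2\pi(n)},
\]
where $\pi(n)$ is the critical probability of four alternating arms from an edge to distance $n$~\cite{Kesten}. On the triangular lattice the corresponding quantity is $n^{-3/4+o(1)}$~\cite{SW}.

\subsection{Noise sensitivity and stability}
Our main theorem locates the noise threshold of the planar MST.

\begin{theorem}\label{thm:main}
Consider the MST of $\bbZ^2$ under either noise, and let $\eps=\eps_n$.
\begin{enumerate}
\item If $\sigma(\eps)/r(n)\to\infty$, then along every subsequence on which $M_n$ converges in distribution, $(M_n,M_n^\eps)$ converges to two independent copies of the limit.
\item If $\sigma(\eps)/r(n)\to0$, then $d(M_n,M_n^\eps)\to0$ in probability.
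\end{enumerate}
\end{theorem}

Part (1) is a consequence of a stronger statement. Write $\Lambda_n=[-n,n]^2\cap\bbZ^2$.

\begin{theorem}\label{thm:plane}
Fix $k\ge2$, $a>0$ and $\lambda\in\mathbb R$. Let $X$ be one of the following.
\begin{enumerate}[(a)]
\item The subtree of $\bbM$ spanned by $k$ independent uniform vertices of $\Lambda_n$, together with these vertices and the weights of its edges.
\item The collection of clusters of diameter at least $an$ of $\{e\subset\Lambda_n:w_e\le\frac12+\lambda r(n)\}$, together with the weights of their edges.
\end{enumerate}
There are $c,C>0$ such that, under either noise, for all $n$ and $\eps$ and every measurable function $f$ with values in $[0,1]$,
\[
\Var\big(\bbE[f(X^\eps)\mid W]\big)\le C\Big(\frac{r(n)}{\sigma(\eps)}\Big)^{c}.
\]
\end{theorem}

In (a) the conditional expectation also averages over the $k$ vertices. The theorem says that above the threshold, knowing all the original weights does not help to predict any event of $X^\eps$. The function $f$ may depend on $n$ and may read microscopic details. For example, (a) covers the graph distances in $\bbM$ between random vertices under any normalization, and (b) covers cluster volumes, chemical distances and the minimum spanning trees of the clusters.

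For crossing events, the threshold $r(n)$ is a theorem of Garban, Pete and Schramm~\cite{GPSfourier}, proved through a detailed study of the Fourier spectrum. It was extended to combinations of crossing events in~\cite{GHSS}, and Tassion and Vanneuville~\cite{TV} gave a proof by differential inequalities. These works use the description of pivotal edges by arm events, and for crossings they give precise decay rates, which we do not obtain. We know of no earlier sharp result for the planar MST, or for general events of the large clusters.

\subsection{The minimum spanning forest in high dimension}
Let $G$ be one of the following graphs, let $V$ be its number of vertices, and fix $\lambda\in\mathbb R$.
\begin{itemize}
\item The complete graph $K_n$, with $p=(1+\lambda V^{-1/3})/n$.
\item The hypercube $\{0,1\}^n$, with $p=(1+\lambda V^{-1/3})p_c$, where $p_c$ is the critical value defined in~\cite{BCHSS1}.
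\item The torus $(\bbZ/n\bbZ)^d$ of fixed dimension $d\ge11$, with $p=p_c(\bbZ^d)$.
\end{itemize}
Let $\bbG=\{e:w_e\le p\}$. Its largest components have order $V^{2/3}$ vertices.

\begin{theorem}\label{thm:high}
Consider the resampling noise and fix $a>0$.
\begin{enumerate}
\item Let $X$ be the collection of weighted components of $\bbG$ with at least $aV^{2/3}$ vertices. There is $C$ such that for all $n$ and $\eps$ and every measurable $f$ with values in $[0,1]$,
\[
\Var\big(\bbE[f(X^\eps)\mid W]\big)\le C(\eps V^{1/3})^{-1/100}.
\]
\item If $\eps V^{1/3}\to0$, then the expected number of pairs of vertices that are connected in exactly one of $\bbG$ and $\bbG^\eps$ is $o(V^{4/3})$.
\end{enumerate}
\end{theorem}

The minimum spanning forest of the large components is a function of $X$. On $K_n$, Part (1) therefore contains the sensitivity of the components due to Lubetzky and Peled~\cite{LP} and Frilet~\cite{Frilet}, and that of the forest, from which the sensitivity of the tree is derived in~\cite{IP}. It also removes the restriction to continuity sets from these statements about the critical window. On the hypercube, combined with the scaling limit of Blanc-Renaudie, Broutin and Nachmias~\cite{BBN}, it shows that the rescaled largest components before and after the noise converge to independent copies. To our knowledge the threshold was not previously known on the hypercube or on tori.

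\subsection{Revealment after noise}
Schramm and Steif~\cite{SS} proved that a function is noise sensitive if it can be computed by an algorithm that reads each bit with small probability $\delta$. Their theorem applies to all such functions, but it requires $\eps\gg\sqrt\delta$. This gives $n^{-1/8+o(1)}$ for crossings on the triangular lattice, and $n^{-1/6}$ for critical random graphs~\cite{RS}. We recover the missing range by running the algorithm on the \emph{noisy} weights and measuring its revealment \emph{conditionally on the original ones}.

Let $f=f(W,\zeta)\in[0,1]$, where $\zeta$ is auxiliary randomness independent of the weights. An \emph{algorithm} sees $\zeta$ and possibly further independent coins. It queries weights from a fixed finite set one at a time, adaptively, and outputs a guess for $f$ in $[0,1]$. Let $J(W)$ be the set of queried edges on input $W$, and put
\begin{equation}\label{eq:delta}
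\delta_f(t)=\inf\Big\{\bbP(\text{the guess is wrong})+\bbE\Big[\sup_e\,\bbP\big(e\in J(W^t)\mid W\big)\Big]\Big\},
\end{equation}
the infimum being over all algorithms. By the Markov property and Jensen's inequality, $\delta_f$ is nonincreasing.

\begin{theorem}\label{thm:reveal}
For any countable set of edges, either noise and every such $f$,
\[
\Var\big(\bbE[f(W^\eps,\zeta)\mid W]\big)\le\delta_f(1)+2\int_\eps^1\delta_f(t)\,\frac{dt}t .
\]
\end{theorem}

To apply this to a cluster exploration, one has to show that after noise above the critical window, no edge is likely to lie in a large cluster given $W$. This is much weaker than decorrelation, and it can be checked directly.

The proof of Theorem~\ref{thm:reveal} combines two known ideas. One is the random restriction argument of Linial, Mansour and Nisan~\cite{LMN}, a relative of which appears in~\cite{GPSfourier}. The other is the level-one case of the Schramm--Steif inequality, which is also due to O'Donnell and Servedio~\cite{OS}. Algorithms run conditionally on an environment were used for continuum and Voronoi percolation in~\cite{ABrGM,AGMT}.

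Section~\ref{sec:prelim} collects the percolation estimates that we use. Theorem~\ref{thm:reveal} is proved in Section~\ref{sec:reveal}, the planar results in Section~\ref{sec:plane}, and Theorem~\ref{thm:high} in Section~\ref{sec:high}. Section~\ref{sec:open} lists some open problems.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
An edge is \emph{$p$-open} if its weight is at most $p$, and a \emph{$p$-cluster} is a component of the $p$-open edges. In the plane we use the supremum norm, write $B(x,m)=x+\Lambda_m$, and round radii to integers without comment. The positive constants $c,C$ may change from line to line. They may depend on the fixed parameters in the theorems, but never on $n$, $t$, $\eps$ or $f$.

\subsection{Near-critical percolation in the plane}
An edge $e$ \emph{has four arms to distance $m$} in a configuration if, inside the box of radius $m$ around $e$ and without using $e$, its two endpoints are connected to the boundary of the box but not to each other. The probability of this at $p=1/2$ is $\pi(m)$. Besides the Russo--Seymour--Welsh (RSW) theorem, we use three standard facts about $\bbZ^2$.

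First, quasi-multiplicativity and the fact that the four-arm exponent is less than $2$~\cite{Kesten,Nolin} give $\kappa>0$ such that
\begin{equation}\label{eq:r}
(m/m')^2\le\frac{r(m')}{r(m)}\le C(m/m')^{\kappa}\qquad(m\le m').
\end{equation}

Second, the correlation length $L(p)$ satisfies $r(L(p))\asymp p-\frac12$, and the probability of not crossing a rectangle decays exponentially beyond $L(p)$~\cite{Kesten,Nolin}. With~\eqref{eq:r} this gives, for $p\in[\frac12,\frac34]$,
\begin{equation}\label{eq:super}
\bbP\big([0,4m]\times[0,m]\text{ has no $p$-open lengthwise crossing}\big)\le Ce^{-c\sqrt{(p-1/2)/r(m)}}.
\end{equation}
By duality, the same bound holds for closed dual crossings at level $1-p$.

Third, suppose that the edges are independently declared \emph{open}, \emph{closed} or \emph{undecided}, with a common law. A \emph{settlement} is a configuration obtained by opening or closing each undecided edge. Call $e$ \emph{$m$-important} if it has four arms to distance $m$ in some settlement. This does not depend on the declaration of $e$. Near-critical stability states that if the probabilities of being declared open and of being declared closed are both at least $\frac12-\lambda r(m)$, then
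\begin{equation}\label{eq:stab}
\bbP(e\text{ is $m$-important})\le C_\lambda\,\pi(m).
\end{equation}
See~\cite[\S1.3]{GPSmst} for the statement on $\bbZ^2$, and~\cite[Lemma~6.3]{DSV} and~\cite[Lemma~8.4]{GPSdyn} for the proof.

\subsection{Paths in the MST}
If $\gamma$ is the tree path between $u$ and $v$, and $z$ is an edge of $\gamma$, then
\begin{equation}\label{eq:cut}
u\text{ and }v\text{ are not connected in }(\gamma\setminus\{z\})\cup\{e:w_e<w_z\}.
\end{equation}
In particular, the tree path between two vertices of one $p$-cluster is $p$-open. Also, an edge of $\bbM$ belongs to the minimum spanning forest of every subgraph containing it.

\begin{lemma}\label{lem:local}
For $1\le m\le m'$, the subtree of $\bbM$ spanned by $B(u,m)$ is contained in $B(u,m')$ with probability at least $1-C(m/m')^c$.
\end{lemma}
\begin{proof}
By RSW, with this probability there is a $\frac12$-open circuit around $B(u,m)$, surrounded by a closed dual circuit at level $\frac12$ inside $B(u,m')$. An excursion of a tree path outside the open circuit has both ends on that circuit. It is therefore $\frac12$-open and cannot cross the dual circuit.
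\end{proof}

Let $\mathcal N(p,\rho,R)$ be the event that some $p$-cluster contains, for every $u\in\Lambda_R$, a circuit in $B(u,\rho)$ that surrounds $u$. Applying~\eqref{eq:super} to a grid of overlapping rectangles gives, for $C\le\rho\le R$ and $p\in[\frac12,\frac34]$,
\begin{equation}\label{eq:net}
\bbP\big(\mathcal N(p,\rho,R)^c\big)\le C(R/\rho)^2e^{-c\sqrt{(p-1/2)/r(\rho)}}.
\end{equation}

\subsection{Two-point functions in high dimension}\label{sec:twopoint}
The three graphs of Theorem~\ref{thm:high} are Cayley graphs of abelian groups, and their degree $\Delta$ satisfies $p\Delta\le C$. Let $\tau_\theta(x)$ be the probability that $0$ and $x$ are connected at level $\theta$, and let $\chi(\theta)=\sum_x\tau_\theta(x)$. Then $\chi(p)\le CV^{1/3}$, and there is a function $\ell\ge0$ on $G$ such that
\begin{equation}\label{eq:two}
\tau_\theta(x)\le\ell(x)+\frac C{tV}\qquad\text{for }V^{-1/3}\le t\le1\text{ and }\theta\le(1-t/4)p .
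\end{equation}
We recall the reasons, and the size of $\ell$, in each case.

On the complete graph and the hypercube, $\chi(p)\le CV^{1/3}$ and $\chi(\theta)\le C/t$ by~\cite[Theorems~1.2 and~1.3]{BCHSS1} and~\cite{BCHSS2}. On $K_n$ we can then take $\ell=\mathbf 1_{\{0\}}$, by symmetry.

On the hypercube, $p=\frac1{n-1}+O(n^{-3})$, and there is $n_0=O(n\log n)$ such that the non-backtracking walk is at any given vertex at time $n_0$ with probability at most $C/V$; see~\cite{HN} and~\cite[\S1.3]{BBN}. Let $\ell(x)$ be the sum of $p^{|\gamma|}$ over the non-backtracking walks $\gamma$ from $0$ to $x$ of length less than $n_0$. Splitting a longer open path after $n_0$ steps and using the BK inequality gives $\tau_\theta\le\ell+C\chi(\theta)/V$. Moreover $\|\ell\|_1\le Cn_0\le C\log^2V$.

On the torus, let $\langle x\rangle$ be one plus the distance from $0$ to $x$. The plateau estimates of Hutchcroft, Michta and Slade~\cite{HMS}, which hold for $d\ge11$, give~\eqref{eq:two} with $\ell(x)=C\langle x\rangle^{2-d}$, as well as
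\begin{equation}\label{eq:plateau}
\tau_p(x)\le C\langle x\rangle^{2-d}+CV^{-2/3}.
\end{equation}
Here $\|\ell\|_1\le Cn^2$. Thus $\|\ell\|_1\le CV^{2/11}$ in all three cases.

\section{Proof of Theorem~\ref{thm:reveal}}\label{sec:reveal}
Let $F(W)=\bbE[f(W,\zeta)\mid W]$, let $P_tF(W)=\bbE[F(W^t)\mid W]$, and put $v(t)=\Var(P_tF)$. We have to bound $v(\eps)$. Given $W$, the weights $w_e^t$ are independent, and we consider the linear part of $F(W^t)$ in these variables:
\[
h_e=\bbE[F(W^t)\mid W,w_e^t]-P_tF(W),\qquad L(t)=\sum_e\bbE[h_e^2].
\]

\begin{lemma}\label{lem:der}
For $t>0$ we have $-t\,v'(t)\le L(t)$ and $2v(t)\le-v'(t)$.
\end{lemma}
\begin{proof}
The semigroup of a single weight has an orthonormal eigenbasis $(\phi_i)_{i\ge0}$ with $\phi_0=1$ and eigenvalues $e^{-t\mu_i}$, where $\mu_0=0$. For $i\ge1$ we have $\mu_i=1$ under resampling and $\mu_i=i$ under Gaussian noise. Expand $F=\sum_\alpha\hat F(\alpha)\prod_e\phi_{\alpha_e}(w_e)$ over finitely supported $\alpha$, and write $|\alpha|=\sum_e\mu_{\alpha_e}$. Then
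\[
v(t)=\sum_{\alpha\ne0}\hat F(\alpha)^2e^{-2t|\alpha|},
\]
which gives the second inequality, since $|\alpha|\ge1$.

The variable $\bbE[F(W^t)\mid W,w_e^t]$ is obtained by applying the semigroup to all coordinates of $F$ except $e$, and evaluating at $W$ with $w_e$ replaced by $w^t_e$. This argument has the law of $W$. Hence
\[
L(t)=\sum_\alpha\hat F(\alpha)^2e^{-2t|\alpha|}\sum_e\big(e^{2t\mu_{\alpha_e}}-1\big)\ge\sum_\alpha\hat F(\alpha)^2\,2t|\alpha|\,e^{-2t|\alpha|}=-t\,v'(t).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:one}
For $t>0$ we have $L(t)\le2\delta_f(t)$.
\end{lemma}
\begin{proof}
Fix an algorithm and run it on $W^t$. Write $J=J(W^t)$, let $\tilde f$ be the guess, and let $f$ stand for $f(W^t,\zeta)$. Let $\bbP'$ and $\bbE'$ denote conditioning on $W$. Under $\bbP'$ the $h_e$ are independent and centered, and $h_e$ is a function of $w^t_e$. Put $h=\sum_eh_e$ and $S=\bbE'[h^2]\le1$. Since $\bbE'[fh_e]=\bbE'[h_e^2]$, we have $S=\bbE'[fh]$.

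Given everything that the algorithm has seen, the unqueried weights keep their laws. Therefore $\bbE'[\tilde fh]=\bbE'[\tilde f\sum_{e\in J}h_e]$. The last sum, taken in the order of the queries, is a martingale, and the event $\{e\in J\}$ is independent of $w_e^t$. Thus
\[
\bbE'\Big[\Big(\sum_{e\in J}h_e\Big)^2\Big]=\sum_e\bbP'(e\in J)\,\bbE'[h_e^2]\le S\sup_e\bbP'(e\in J).
\]
By the Cauchy--Schwarz inequality,
\[
S=\bbE'[(f-\tilde f)h]+\bbE'[\tilde fh]\le\sqrt{S\,\bbP'(\tilde f\ne f)}+\sqrt{S\sup_e\bbP'(e\in J)}.
\]
Hence $S\le2\bbP'(\tilde f\ne f)+2\sup_e\bbP'(e\in J)$. Take expectations and optimize over the algorithm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reveal}]
The two lemmas give $-v'(t)\le2\delta_f(t)/t$ and $v(1)\le\delta_f(1)$. Integrate the first inequality from $\eps$ to $1$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:plane}}\label{sec:plane}
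\subsection{Noise sensitivity of the planar MST}
We first show that, for most $W$, the noise has a chance of blocking a given annulus. The reason is that only a bounded number of random choices need to go the right way.

\begin{lemma}\label{lem:block}
For all $\xi>0$ and $C_0$ there are $c_1>0$ and $C_1$ with the following property. Let $m\ge C_1$, $\frac12\le p\le\frac12+C_0r(m)$ and $t\le1$, and assume $\sigma(t)\ge C_1r(m)$. Let $E$ be the event that no $p$-open path of $W^t$ crosses the annulus $A=\Lambda_{8m}\setminus\Lambda_m$. Then
\[
\bbP\big(\bbP(E\mid W)\ge c_1\big)\ge1-\xi.
\]
\end{lemma}
\begin{proof}
Let $q_e=\bbP(w_e^t\le p\mid w_e)$ and $\nu=2\,\bbE[\min(q_e,1-q_e)]$. We may assume that $p\le0.6$, and then $\nu\ge c\sigma(t)$. Indeed, under resampling $\min(q_e,1-q_e)\ge(1-e^{-t})(1-p)$. Under Gaussian noise, $\min(q_e,1-q_e)\ge\Phi(-1)$ whenever $|e^{-t}g_e^0-\Phi^{-1}(p)|\le\sqrt{1-e^{-2t}}$, which has probability at least $c\sqrt t$.

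Let $\lambda$ be a large constant, chosen below, and take $C_1$ so large that $2\lambda r(m)\le\min(\nu,\frac15)$. Given $W$, we generate the $p$-open edges of $W^t$ in two stages. In the first stage each edge $e$ is independently declared undecided with probability
\[
s_e=\frac{2\lambda r(m)}\nu\cdot2\min(q_e,1-q_e),
\]
open with probability $q_e-s_e/2$, and closed otherwise. In the second stage the undecided edges are settled by fair coins. This produces the correct conditional law. Without conditioning on $W$, the declarations are independent and identically distributed. An edge is declared open with probability $p-\lambda r(m)$, and closed with probability $1-p-\lambda r(m)$.

Let $A'=\Lambda_{6m}\setminus\Lambda_{3m}$. By the dual form of~\eqref{eq:super}, we can choose $\lambda$ so that, with probability at least $1-\xi/4$, the edges declared open do not cross $A'$. By~\eqref{eq:stab}, the expected number of undecided $m$-important edges in $A'$ is at most $Cm^2\lambda r(m)\,C_{\lambda+C_0}\pi(m)$, which is bounded in $m$. So there is $K$ such that this number is at most $K$ with probability at least $1-\xi/4$.

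Suppose that both events hold. Say that a set $Z$ of undecided edges of $A'$ \emph{blocks} if $A$ is not crossed in the settlement that closes $Z$ and opens every other undecided edge. The set of all undecided edges of $A'$ blocks. Let $Z$ be a minimal blocking set. Each edge of $Z$ is pivotal for the crossing of $A$ in the corresponding settlement, and lies at distance more than $m$ from the boundary of $A$. It is therefore $m$-important, so $|Z|\le K$. The event $E$ occurs if the coins close all of $Z$.

Thus, with probability at least $1-\xi/2$, the conditional probability of $E$ given $W$ and the declarations is at least $2^{-K}$. By Markov's inequality, the lemma holds with $c_1=2^{-K-1}$.
\end{proof}

The probability of failure in Lemma~\ref{lem:block} can be made as small as we wish. This lets us control all vertices at once.

\begin{lemma}\label{lem:arm}
Let $t\le1$ and $Q=(\sigma(t)/r(n))^{1/7}$, and assume that $Q$ exceeds a large absolute constant. Put $p=\frac12+r(n/Q^2)$. Let $E_x$ be the event that, in $W^t$, a $p$-open path joins $x$ to distance $n/(2Q)$ from $x$. Then
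\[
\bbE\Big[\max_{x\in\Lambda_{Qn}}\bbP(E_x\mid W)\Big]\le CQ^{-c}.
\]
\end{lemma}
\begin{proof}
Let $m_0=n/Q^3$ and $N=\lfloor\log_9Q\rfloor$. Since $Q^7\le1/r(n)\le n^2$, we have $m_0\ge n^{1/7}\ge\sqrt Q$. For $m_0\le m\le n/Q^2$, the bounds~\eqref{eq:r} give $p\le\frac12+C_0r(m)$ with an absolute constant $C_0$, and $r(m)\le Q^6r(n)=\sigma(t)/Q$. So for any fixed $\xi$, Lemma~\ref{lem:block} applies at all these scales once $Q$ is large.

Cover $\Lambda_{Qn}$ by at most $CQ^8$ boxes $B(y,m_0)$. Around each $y$, consider the $N$ disjoint annuli $B(y,8m)\setminus B(y,m)$ with $m=9^jm_0$, $0\le j<N$. Call an annulus \emph{good} if, given $W$, it is blocked in $W^t$ with probability at least $c_1$. These annuli are good independently, each with probability at least $1-\xi$. Fix $\xi$ so small that $2^N\xi^{N/2}\le9^{-9N}$. Then, outside an event of probability $CQ^8\cdot Q^{-9}$, at least half of the annuli around every $y$ are good.

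For $x\in B(y,m_0)$, the event $E_x$ requires all the annuli around $y$ to be crossed. These crossings are independent given $W$. Outside the exceptional event we therefore have $\bbP(E_x\mid W)\le(1-c_1)^{N/2}\le CQ^{-c}$ for all $x\in\Lambda_{Qn}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $Q$ and $p$ be as in Lemma~\ref{lem:arm}, and put $\rho=n/Q$. It suffices to prove
\begin{equation}\label{eq:goal}
\delta_f(t)\le CQ^{-c}.
\end{equation}
Indeed, $\sigma(t)$ is a power of $t$, so Theorem~\ref{thm:reveal} then gives the result. Since $\delta_f\le1$, we may assume that $Q$ is large.

(a) Let $\zeta=(u_1,\dots,u_k)$ be the random vertices. The algorithm queries every edge in the boxes $B(u_i,\rho)$, and explores the $p$-clusters of the graph $\Lambda_{Qn}$ that meet these boxes. It computes the minimum spanning forest of the queried edges, and applies $f$ to the part spanned by $u_1,\dots,u_k$. If these vertices are not connected in the forest, it outputs $0$.

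The guess is correct whenever all edges of $X$ have been queried. We claim that this holds if $X\subset\Lambda_{Qn}$ and $\mathcal N(p,\rho,n)$ occurs. Let $e$ be an edge outside the boxes on the tree path from $u_i$ to $u_j$. This path meets the circuit around $u_i$ before $e$, and meets the circuit around $u_j$ after $e$. The two circuits are in one $p$-cluster, so the part of the path between them is $p$-open, and $e$ is queried.

By~\eqref{eq:r} we have $(p-\frac12)/r(\rho)\ge cQ^\kappa$. Lemma~\ref{lem:local} and~\eqref{eq:net} now bound the probability of a wrong guess by $CQ^{-c}+CQ^2\exp(-cQ^{\kappa/2})$.

Run the algorithm on $W^t$. A given edge is within distance $2\rho$ of some $u_i$ with probability at most $CQ^{-2}$, independently of the weights. Otherwise it is queried only if $E_x$ occurs for one of its endpoints $x$. Lemma~\ref{lem:arm} gives~\eqref{eq:goal}.

(b) The algorithm draws a grid of horizontal and vertical lattice lines with spacing $an/2$, shifted uniformly at random. It explores the clusters of $\Lambda_n$ at level $\frac12+\lambda r(n)$ that meet the grid. This finds every cluster of diameter at least $an$, so the guess is always correct. A given edge is within distance $\rho$ of the grid with probability at most $C/Q$. Since $\frac12+\lambda r(n)\le p$ for large $Q$, any other edge is queried only if $E_x$ occurs for one of its endpoints. Again Lemma~\ref{lem:arm} gives~\eqref{eq:goal}.
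\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part (1)]
Let $\phi$ be a Lipschitz function of families of curves, with values in $[0,1]$. Choose a constant $K$ with all $x_i\in(-K,K)^2$, and use Theorem~\ref{thm:plane}(a) in $\Lambda_{Kn}$, noting that $r(Kn)\asymp r(n)$. For small $b>0$, let $H$ be the event that $u_i\in B(nx_i,bn)$ for all $i$. Let $f$ be $\mathbf 1_H$ times the value of $\phi$ on the rescaled paths between the $u_i$.

For fixed $b$, the probability of $H$ is bounded away from $0$. Hence the variance of $\bbE[f(X^\eps)\mid W]/\bbP(H)$ tends to $0$. By Lemma~\ref{lem:local}, the $L^2$ distance between this variable and $\bbE[\phi(M^\eps_n)\mid W]$ tends to $0$ as $n\to\infty$ and then $b\to0$. It follows that $\Var(\bbE[\phi(M^\eps_n)\mid W])\to0$. Thus $\Cov(\psi(M_n),\phi(M_n^\eps))\to0$ for every bounded $\psi$, which proves the claim.
\end{proof}

\subsection{Noise stability of the planar MST}
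We now assume that $\sigma(\eps)/r(n)\to0$. As in~\cite{GPSmst}, the idea is that a macroscopic path is determined by boundedly many important edges. We show that the noise changes neither these edges nor their order.

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part (2)]
It suffices to treat a single path, between the vertices $u$ and $v$ nearest to $nx_1$ and $nx_2$. Write $W'=W^\eps$. Fix $a>0$, small compared with $|x_1-x_2|$, and put $p^\pm=\frac12\pm\lambda r(n)$. By Lemma~\ref{lem:local}, \eqref{eq:super} and~\eqref{eq:net}, we can choose $b$ small, then $K$ large, and then $\lambda$ large, so that for large $n$ the following hold with probability at least $1-a$, for both $W$ and $W'$.
\begin{enumerate}[(i)]
\item The subtrees spanned by $B(u,bn)$, by $B(v,bn)$ and by their union are contained in $B(u,an)$, $B(v,an)$ and $\Lambda_{Kn}$ respectively.
\item Every $p^-$-cluster that meets $\Lambda_{Kn}$ has diameter at most $an$.
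\item Both boxes $B(u,bn)$ and $B(v,bn)$ have horizontal and vertical $p^+$-open crossings, and these all lie in one $p^+$-cluster.
\end{enumerate}

Declare an edge open if $\max(w_e,w'_e)\le p^-$, closed if $\min(w_e,w'_e)>p^+$, and undecided otherwise. The probability that $w_e$ and $w_e'$ lie on opposite sides of $p^-$ or of $p^+$ is $O(\sigma(\eps))=o(r(n))$. So an edge is undecided with probability $(2\lambda+o(1))r(n)$, and~\eqref{eq:stab} applies. Let $\cI$ be the set of undecided $(bn/2)$-important edges in $\Lambda_{Kn}$. By~\eqref{eq:stab} and~\eqref{eq:r}, $\bbE|\cI|$ is bounded in $n$.

The set $\cI$ is determined by the declarations. Given these, the pairs $(w_e,w_e')$ of the undecided edges are independent. For each of them, $w_e$ is asymptotically uniform on $(p^-,p^+]$, and $|w_e-w'_e|/r(n)\to0$ in probability. Let $I_e$ be the closed interval with endpoints $w_e$ and $w'_e$. With probability tending to $1$,
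\begin{enumerate}[(i)]\setcounter{enumi}{3}
\item the intervals $I_e$, $e\in\cI$, are pairwise disjoint and contained in $(p^-,p^+]$.
\end{enumerate}
Assume (i)--(iv) from now on.

Let $A_u$ be the union of a horizontal $p^+$-open crossing of $B(u,bn)$ in $W$ and a vertical one in $W'$. This is a connected set of diameter $2bn$. Define $A_v$ in the same way. Contract $A_u$ and $A_v$ to two vertices, and let $\gamma$ and $\gamma'$ be the paths between them in the MSTs of the contracted graph, for $W$ and $W'$ respectively.

Contraction only deletes edges from the MST. So $\gamma$ is a path of $\bbM$ from $A_u$ to $A_v$. By (i), it lies in $\Lambda_{Kn}$ and is within distance $Can$ of the path of $\bbM$ from $u$ to $v$. By (iii) it is $p^+$-open. The same holds for $\gamma'$ with respect to $W'$. It remains to show that $d(\gamma,\gamma')\le Can$.

\begin{claim}\label{clm}
Let $z$ be an edge of $\gamma$ with $w_z>p^-$. Then $z\in\cI$, and $A_u$ is not connected to $A_v$ in
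\[
H_z=\big(A_u\cup A_v\cup\gamma\cup\{e\subset\Lambda_{Kn}:\min I_e<\max I_z\}\big)\setminus\{z\}.
\]
\end{claim}
\begin{proof}
The configuration $\omega=(A_u\cup A_v\cup\gamma\cup\{e:w_e<w_z\})\setminus\{z\}$ is a settlement, and $z$ is undecided. By~\eqref{eq:cut} in the contracted graph, $A_u$ and $A_v$ are not connected in $\omega$. Adding $z$ connects them. Both sets have diameter $2bn$, so $z$ has four arms to distance $bn/2$. Thus $z\in\cI$.

Now add the edges of $H_z\setminus\omega$ to $\omega$ one at a time. Each such edge $e$ has $w_e>w_z$ and $\min I_e<\max I_z$. It is therefore undecided, and $I_e$ meets $I_z$. If adding $e$ connected $A_u$ to $A_v$ for the first time, then $e$ would have four arms to distance $bn/2$ in a settlement. This would give $e\in\cI$, contrary to (iv).
\end{proof}

The claim also holds with the roles of $W$ and $W'$ exchanged. Order $\cI$ by the position of the intervals $I_e$. Suppose that some edge of $\cI$ lies on exactly one of the two paths. Let $z$ be the highest such edge, and say that it lies on $\gamma$. Every edge $e$ of $\gamma'$ either lies on $\gamma$, or is an edge of $\cI$ below $z$, or has $w'_e\le p^-$. Hence $\gamma'\subset H_z$, which contradicts the claim. So $\gamma$ and $\gamma'$ contain the same edges of $\cI$.

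For each such edge $z$, the same reasoning shows that $H_z$ contains both $\gamma\setminus\{z\}$ and $\gamma'\setminus\{z\}$. Another common edge therefore precedes $z$, on either path, exactly when it lies in the component of $A_u$ in $H_z$. So the two paths visit the edges of $\cI$ in the same order. The remaining pieces of each path are $p^-$-open for its own weights, by the claim, and have diameter at most $an$, by (ii). Matching corresponding pieces gives $d(\gamma,\gamma')\le Can$. Since $a$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:high}}\label{sec:high}
\subsection{Noise sensitivity of the large components}
Let $1\le N\le V^{2/3}$. We use the algorithm that makes each vertex a \emph{seed} independently with probability $h=NV^{-2/3}$, and queries all edges that touch the components of the seeds in $\bbG$. Let $\mathcal K$ be the union of these components.

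The expected number of components with at least $aV^{2/3}$ vertices is at most $V\chi(p)/(a^2V^{4/3})\le C$. So the algorithm finds all of $X$, except with probability at most $Ce^{-aN}$. To bound its revealment we need two moment estimates, in which $\ell$ is the function from \S\ref{sec:twopoint}.

\begin{lemma}\label{lem:mom}
Let $Y=\sum_{y\in\mathcal K}\ell(y)$. Then $\bbE|\mathcal K|^4\le CN^4V^{8/3}$ and $\bbE Y^4\le CN^4V^{-1/7}$.
\end{lemma}
\begin{proof}
For a function $g\ge0$ on $G$, define $u_1=\tau_p*g$ and $u_j=\tau_p*\sum_{i=1}^{j-1}u_iu_{j-i}$ for $2\le j\le4$. By the tree-graph inequalities of Aizenman and Newman~\cite{AN}, the $j$-th moment of the sum of $g$ over the component of $x$ is at most $Cu_j(x)$. Group four points of $\mathcal K$ according to their components, and apply the BK inequality. This gives
\begin{equation}\label{eq:part}
\bbE\Big[\Big(\sum_{y\in\mathcal K}g(y)\Big)^4\Big]\le C\sum_{\mathcal P}\prod_{B\in\mathcal P}h\,\|u_{|B|}\|_1,
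\end{equation}
where $\mathcal P$ runs over the partitions of $\{1,2,3,4\}$. For $g=1$ we have $u_j\le C\chi(p)^{2j-1}$, so $h\|u_j\|_1\le CNV^{2j/3}$. This proves the first bound.

On the complete graph and the hypercube, $Y\le\|\ell\|_1\le C\log^2V$ and $\bbE Y\le h\chi(p)\|\ell\|_1$. Hence $\bbE Y^4\le CNV^{-1/3}\log^8V$, which suffices.

On the torus, take $g=\ell$ and put $\psi(x)=\langle x\rangle^{4-d}+n^2V^{-2/3}$. By~\eqref{eq:plateau} and the usual convolution estimate for powers of $\langle x\rangle$, we have $u_1\le C\psi$. Since $2d-8>d$, we also have $\tau_p*\langle\cdot\rangle^{8-2d}\le C\langle\cdot\rangle^{2-d}+CV^{-2/3}$. Moreover $\chi(p)\,n^4V^{-4/3}\le Cn^2V^{-2/3}$. Thus $\tau_p*\psi^2\le C\psi$, and by induction $u_j\le C\psi$ for $j\le4$. Finally,
\[
h\|\psi\|_1\le Ch\,n^2V^{1/3}=CNV^{2/d-1/3}\le CNV^{-1/7},
\]
and~\eqref{eq:part} gives the second bound.
\end{proof}

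The next lemma replaces Lemma~\ref{lem:arm}. Following Lubetzky and Peled~\cite{LP}, we use the fact that the edges surviving the noise form a subcritical graph.

\begin{lemma}\label{lem:quenched}
If $1\le tV^{1/3}\le V^{1/28}$, then
\[
\bbE\Big[\max_x\bbP(x\in\mathcal K^t\mid W)\Big]\le CN(tV^{1/3})^{-1/4}.
\]
\end{lemma}
\begin{proof}
Let $s=1-e^{-t}$. Given $W$, the graph $\bbG^t$ has the law of $\bbI\cup\bbF$, where $\bbI$ is obtained from $\bbG$ by deleting each edge independently with probability $s(1-p)/(1-sp)$, and $\bbF$ is an independent percolation with parameter $sp$. Unconditionally, $\bbI$ is a percolation with parameter $\theta\le(1-t/4)p$. By~\eqref{eq:two} and the upper bound on $t$,
\[
\chi(\theta)\le\|\ell\|_1+C/t\le C/t.
\]
Let $\beta(x)$ be the conditional probability, given $\bbI$, that $x$ is connected to a seed in $\bbI\cup\bbF$. It takes a constant value $\beta(D)$ on each component $D$ of $\bbI$. Since $\bbP(x\in\mathcal K^t\mid W)=\bbE[\beta(x)\mid W]$, it suffices by Jensen's inequality to show that
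\begin{equation}\label{eq:four}
\bbE\sum_D\beta(D)^4\le\frac{CN^4}{tV^{1/3}}.
\end{equation}

If $D$ is connected to a seed, then either it contains a seed, or some edge of $\bbF$ leads from $D$ to a vertex that is connected to a seed off $D$. Hence
\[
\beta(D)\le\sum_{x\in D}\Big(h+sp\sum_{y\sim x,\ y\notin D}\beta_{G\setminus D}(y)\Big),
\]
where $\beta_{G\setminus D}$ is computed in the graph with $D$ removed. Given that $D$ is a component, $\bbI$ is an unconditioned percolation on $G\setminus D$. So $\beta_{G\setminus D}$ is stochastically dominated by a copy $\beta'$ of the field $\beta$, independent of $\bbI$. Put $\phi(x)=h+sp\sum_{y\sim x}\beta'(y)$. The four-point tree-graph inequality~\cite{AN} and translation invariance give
\begin{align}
\bbE\sum_D\beta(D)^4\le\bbE\sum_D\Big(\sum_{x\in D}\phi(x)\Big)^4
&\le3\,\bbE\sum_{x,y}(\tau_\theta*\phi)(x)^2\,\tau_\theta(x-y)\,(\tau_\theta*\phi)(y)^2\notag\\
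&\le3\chi(\theta)\,V\,\bbE\big[(\tau_\theta*\phi)(0)^4\big].\label{eq:tree}
\end{align}

By~\eqref{eq:two}, $\tau_\theta*\phi\le\frac C{tV}\sum_x\phi(x)+\ell*\phi$. The field $\beta'$ is a conditional expectation of the indicator of a copy of $\mathcal K$. Using Jensen's inequality, $sp\Delta\le Ct$ and the symmetry of $\ell$, we obtain
\[
\|(\tau_\theta*\phi)(0)\|_4\le\frac{Ch}t+\frac CV\big\||\mathcal K|\big\|_4+h\|\ell\|_1+Ct\|Y\|_4,
\]
where $\|\cdot\|_4$ is the $L^4(\bbP)$ norm. Each of the four terms is at most $CNV^{-1/3}$. This follows from $t\ge V^{-1/3}$ for the first, from $\|\ell\|_1\le CV^{2/11}$ for the third, and from Lemma~\ref{lem:mom} and $t\le V^{-1/3+1/28}$ for the other two. Substituting in~\eqref{eq:tree} proves~\eqref{eq:four}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}, Part (1)]
We may assume that $\eps\ge V^{-1/3}$. An edge is queried only if one of its endpoints lies in $\mathcal K$. Taking $N=(tV^{1/3})^{1/8}$ in Lemma~\ref{lem:quenched}, we get
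\[
\delta_f(t)\le Ce^{-aN}+CN(tV^{1/3})^{-1/4}\le C(tV^{1/3})^{-1/8}\qquad\text{for }1\le tV^{1/3}\le V^{1/28}.
\]
For larger $t$, monotonicity gives $\delta_f(t)\le CV^{-1/224}$. By Theorem~\ref{thm:reveal}, the variance is at most $C(\eps V^{1/3})^{-1/8}+CV^{-1/224}\log V$. Since $\eps V^{1/3}\le V^{1/3}$, this is at most $C(\eps V^{1/3})^{-1/100}$.
\end{proof}

\subsection{Noise stability of the large components}
\begin{proof}[Proof of Theorem~\ref{thm:high}, Part (2)]
The graphs $\bbG\cap\bbG^\eps$ and $\bbG\cup\bbG^\eps$ are percolations with parameters $p_1\ge(1-\eps)p$ and $p_2\le(1+\eps)p$. The expected number of pairs in question is therefore at most $V(\chi(p_2)-\chi(p_1))$. The differential inequality $\chi'\le\Delta\chi^2$ of~\cite{AN} gives
\[
\frac1{\chi(p_1)}-\frac1{\chi(p_2)}\le C\eps.
\]
Since $\chi(p_1)\le CV^{1/3}$ and $\eps V^{1/3}\to0$, it follows that $\chi(p_2)-\chi(p_1)\le C\eps V^{2/3}=o(V^{1/3})$.
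\end{proof}

\section{Open Problems}\label{sec:open}
Three questions seem particularly natural.

First, is the noise threshold equal to the width of the critical window in dimensions $3\le d\le10$? Theorem~\ref{thm:reveal} reduces the sensitivity half to a bound on conditional connection probabilities. Our two proofs of that bound use planarity and mean-field estimates respectively.

Second, on the hypercube and on tori, Theorem~\ref{thm:high} concerns the minimum spanning forest in the critical window and not the whole tree. To pass to the tree one has to control its growth in the slightly supercritical phase, as~\cite{ABGM} does for $K_n$.

Third, the exponents in Theorems~\ref{thm:plane} and~\ref{thm:high} are not optimized. What is the true rate of decorrelation of the planar MST, and what is the joint limit of $(M_n,M_n^\eps)$ when $\sigma(\eps)/r(n)$ tends to a positive constant? It would also be interesting to know whether graph distances in the planar tree are stable below the threshold, since Theorem~\ref{thm:main}(2) only concerns the shapes of its paths.

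\end{document}
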